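# Minimax Shrinkage of Eigenvalues for an Arbitrary Covariance Matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly how well an unrestricted $p\times p$ covariance matrix can be estimated in relative operator norm from $n$ Gaussian observations, when $p/n\to\gamma\in(0,1)$. The smallest $\varepsilon$ for which an estimator can guarantee $(1-\varepsilon)\Sigma\preceq\hat\Sigma\preceq(1+\varepsilon)\Sigma$ tends to $(\kappa_*-1)/(\kappa_*+1)$. The number $\kappa_*(\gamma)$ is the minimax relative condition number, and is given by an explicit first-order differential equation. It is strictly smaller than the Marčenko–Pastur ratio of the sample covariance. As $\gamma\uparrow1$ it grows like $4(1+\sqrt2)^{2\sqrt2}/(1-\gamma)$, while that ratio grows like $16/(1-\gamma)^2$.

An explicit eigenvalue shrinker attains the bound uniformly over all positive definite $\Sigma$, and also for non-Gaussian data with independent components. The matching lower bound holds on matrices of bounded condition number, and applies even to an oracle that chooses its eigenvalues knowing $\Sigma$. For all $n\ge p\ge2$ we show that the minimax relative condition number has order $n/(n-p+1)$. At $n=p$ this is $p$, against $p^2$ for the sample covariance.

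## 1 Introduction

Let $X_1,\dots,X_n$ be independent $\mathcal N(0,\Sigma)$ vectors in $\mathbb R^p$, and let $S=n^{-1}\sum X_iX_i'=V\Lambda V'$ be the sample covariance, with eigenvalues $\lambda_1,\dots,\lambda_p$. It has been known since James and Stein [14] that $S$ can be improved at every $\Sigma$. They found the exact minimax risk under Stein's loss, which averages the error over directions.

Many uses of a covariance estimate need control of the worst direction, and so call for an operator norm. In the spiked model, where $\Sigma-I$ has fixed rank, Donoho, Gavish and Johnstone [8] found optimal shrinkers for 26 losses, including seven operator norm losses. Donoho and Ghorbani [9] did the same for the relative condition number. Both analyses reduce to $2\times2$ blocks, and this reduction is unavailable when $\Sigma-I$ has rank comparable to $p$. For general spectra, Ledoit and Péché [17] and Ledoit and Wolf [18] obtain optimal shrinkers for averaged losses. In operator norm, rates are well understood [16, 20, 24], but to our knowledge the minimax error for $p$ comparable to $n$ was known only up to constants.

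In this paper we find the exact minimax error in relative operator norm, with no assumption on $\Sigma$, and a shrinker that attains it.

### 1.1 Estimation without a Covariance Model

An estimator is any symmetric-matrix valued function of the data, possibly randomized. We write $\|\cdot\|$ for the operator norm and consider the losses
$$
L(\Sigma,\hat\Sigma)=\|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|,\qquad
K(\Sigma,\hat\Sigma)=\frac{\lambda_{\max}(\Sigma^{-1}\hat\Sigma)}{\lambda_{\min}(\Sigma^{-1}\hat\Sigma)},
$$
with $K=\infty$ unless $\hat\Sigma\succ0$. The first is $L^{O,6}$ of [8], and the second is the loss of [9]. Except in Section 7 we assume:

**[Asy($\gamma$)]** $n\to\infty$ and $p/n\to\gamma\in(0,1)$.

Suprema and infima over $\Sigma$ range over all positive definite matrices. By the Bai–Yin theorem [2], whatever $\Sigma$ may be,
$$
K(\Sigma,S)\to_P\kappa_S(\gamma)=\Big(\frac{1+\sqrt\gamma}{1-\sqrt\gamma}\Big)^2 .
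$$

**Definition 1 (The minimax constant).** Put $r_1=(\sqrt\gamma+\sqrt{1+\gamma})^2$ and let $\rho(r)$ solve
$$
\frac{d\rho}{dr}=\frac{r+\rho^3}{r(r+\rho)},\qquad \rho(r_1)=1. \tag{1.1}
$$
Let $\kappa_*=\kappa_*(\gamma)$ be the first $r>r_1$ at which $\rho(r)^2=r$, and let $\varepsilon_*=(\kappa_*-1)/(\kappa_*+1)$.

In Section 4 we show that $\kappa_*$ is finite, and we obtain from $\rho$, by quadratures, a smooth positive increasing function $w$ on $[0,\gamma]$. Our estimator is $\hat\Sigma_*=V\eta_*(\Lambda)V'$, where
$$
\eta_*(\lambda)=\int_0^\infty\Big(\frac{\lambda}{\lambda+t}\Big)^2\,w\Big(\frac{\gamma\,\mathrm{df}(t)}{p}\Big)\,dt,
\qquad \mathrm{df}(t)=\sum_{j=1}^p\frac{\lambda_j}{\lambda_j+t}. \tag{1.2}
$$
The shrinker $\eta_*$ is positive and increasing. The choice $w\equiv1$ would return $S$.

**Theorem 1 (Exact minimax error).** *Under [Asy($\gamma$)],*
$$
\lim_{n}\ \inf_{\hat\Sigma}\sup_\Sigma\mathbb E\,L(\Sigma,\hat\Sigma)=\lim_n\ \sup_\Sigma\mathbb E\,L(\Sigma,\hat\Sigma_*)=\varepsilon_* .
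$$
*Moreover,*
$$
\inf_\Sigma\mathbb P\{K(\Sigma,\hat\Sigma_*)\le\kappa\}\to1\quad(\kappa>\kappa_*),\qquad
\sup_{\hat\Sigma}\inf_\Sigma\mathbb P\{K(\Sigma,\hat\Sigma)\le\kappa\}\to0\quad(\kappa<\kappa_*).
$$

We have $\kappa_*<\kappa_S$ for every $\gamma$, so $\hat\Sigma_*$ improves on $S$ at first order, at every $\Sigma$. The table shows the size of the gain. Its first three values of $\kappa_*$ are rounded numerical solutions of (1.1), and the last is proved in Proposition 3.

| $\gamma$ | $0.25$ | $0.5$ | $0.9$ | $\gamma\uparrow1$ |
|---|---|---|---|---|
| $\kappa_S$ | $9$ | $34.0$ | $1442$ | $16/(1-\gamma)^2$ |
| $\kappa_*$ | $8.2$ | $24.8$ | $315$ | $4(1+\sqrt2)^{2\sqrt2}/(1-\gamma)$ |

### 1.2 Four key observations

**[Obs. 1]** *Barriers.* An estimator that reweights the Cholesky factor of $S$ has a loss that depends only on the Bartlett factor $T$ and the weights. Every monotone function on $[0,\gamma]$ yields an explicit diagonal matrix lying asymptotically above or below $T'T$ (Proposition 1).

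**[Obs. 2]** *A saddle point.* The closest pair of proportional upper and lower barriers is described by (1.1). The same equation produces a dual certificate showing that no pair is closer (Proposition 2).

**[Obs. 3]** *Averaging gives a scalar shrinker.* The average of a triangular estimator over all orthonormal bases agrees with a rule of the form (1.2) up to a factor $1+o(1)$, uniformly in $S$ (Lemma 5).

**[Obs. 4]** *Small probabilities outweigh volume.* An estimator that beats $\kappa_*$ forces on $T$ an event of probability $e^{-cn^2}$. A prior on matrices of bounded condition number can be made invariant up to a much smaller factor $e^{\delta n^2}$ (Section 6).

### 1.3 Organization of the paper

Section 2 sets up the triangular model. Sections 3, 4 and 5 develop the first three observations and prove the upper bounds of Theorem 1. Section 6 proves the lower bounds, in a form that covers oracles. Section 7 finds the minimax rate for all $n\ge p$, and Section 8 treats non-Gaussian data. Section 9 discusses earlier work and what remains open.

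## 2 Triangular Estimators and a Block Model

Write $\operatorname{chol}(\cdot)$ for the lower triangular Cholesky factor. By Bartlett's decomposition, $\operatorname{chol}(S)=\operatorname{chol}(\Sigma)\,T$. Here $T$ is lower triangular with independent entries, $nT_{ii}^2\sim\chi^2_{n-i+1}$, and $T_{ij}\sim\mathcal N(0,1/n)$ for $i>j$. For a positive diagonal $D$, the triangular estimator of James and Stein [14] is
$$
\Psi_D(S)=\operatorname{chol}(S)\,D\,\operatorname{chol}(S)'.
$$
The matrices $\Sigma^{-1}\Psi_D(S)$, $TDT'$ and $D^{1/2}T'TD^{1/2}$ have the same eigenvalues.

Fix an integer $m$, and put $h=\gamma/m$ and $a_k=1-kh$. Split $\{1,\dots,p\}$ into $m$ consecutive blocks whose sizes differ by at most one. Let $T_m$ be $T$ with its $k$-th diagonal block replaced by $\sqrt{a_k}\,I$, for each $k$. Let $\Delta$ be the diagonal part of $T$, and put $U=T\Delta^{-1}$. Note that $T_m$ is independent of $\Delta$.

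For a positive diagonal matrix $\Omega$ define the submultiplicative norm $\|A\|_\Omega=\|\Omega A\Omega^{-1}\|$. Let $\Omega_m$ equal $2^{-k}I$ on block $k$.

We use the following standard facts [6]. If $G$ is an $N\times k$ standard Gaussian matrix with $N\ge k$, then $\mathbb E\|G\|\le\sqrt N+\sqrt k$. With probability at least $1-2e^{-x^2/2}$, all its singular values lie within $\sqrt k+x$ of $\sqrt N$.

**Lemma 1 (Block approximation).** *For fixed $m$, the following event $\mathcal E_m$ has probability tending to one:*
$$
\|T\|\le4,\qquad\|T_m\|\le4,\qquad\|T-T_m\|\le\frac4{\sqrt m},\qquad\|U-I\|_{\Omega_m}\le\frac{12}{\sqrt{m(1-\gamma)}} .
$$

*Proof.* By Jensen's inequality, replacing some entries of a Gaussian matrix by zero does not increase its expected norm. Gaussian concentration then shows that, with probability tending to one, the first two bounds hold and every block of $T-\Delta$ has norm at most $3/\sqrt m$. Also $\max_i|T_{ii}^2-(1-i/n)|\to_P0$. Hence $|T_{ii}-\sqrt{a_k}|\le\sqrt h+o_P(1)$ on block $k$, which gives the third bound.

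Conjugation by $\Omega_m$ multiplies the $j$-th block subdiagonal by $2^{-j}$, so $\|T-\Delta\|_{\Omega_m}\le6/\sqrt m$. The last bound follows from $U-I=(T-\Delta)\Delta^{-1}$ and $\|\Delta^{-1}\|\to_P(1-\gamma)^{-1/2}$. ∎

## 3 Barriers for the Bartlett Factor

A dot denotes differentiation in $s\in[0,\gamma]$.

**Definition 2 (Profiles and barriers).** A *profile* is a continuous, piecewise $C^1$ function $u:[0,\gamma]\to(0,\infty)$ with $u(0)=1$, whose derivative has constant sign and is bounded away from zero. Its *barrier* is
$$
\beta[u](s)=(1-\gamma)u(\gamma)+\frac{u(s)^2}{\dot u(s)}+2\int_s^\gamma u .
$$

For example, $u(s)=1\pm s/\sqrt\gamma$ gives the constant barriers $(1\pm\sqrt\gamma)^2$, which are the Marčenko–Pastur edges.

There is a discrete version. Given a strictly monotone positive sequence $1=A_1,A_2,\dots,A_{m+1}$, put
$$
z_k=\frac{A_k-A_{k+1}}h,\qquad e_k=\frac1{A_k}+\frac{a_kz_k}{A_k^2},\qquad b_k=\frac{a_k}{A_k}+\frac1{z_k}+h\sum_{l>k}e_l . \tag{3.1}
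$$

**Lemma 2 (Discretization).** *Suppose all $A_k$ and $|z_k|$ lie in $[1/C,C]$. Let $u$ be the piecewise linear profile with $u((k-1)h)=1/A_k$. Then $|b_k-\beta[u](s)|\le C'/m$ for $(k-1)h<s<kh$, where $C'$ depends only on $C$.*

*Proof.* On that interval $\dot u=z_k/(A_kA_{k+1})$. Hence $1/z_k=u^2/\dot u+O(h)$ and $e_k=u+(1-s)\dot u+O(h)$. Therefore
$$
b_k=(1-s)u(s)+\frac{u(s)^2}{\dot u(s)}+\int_s^\gamma\big(u(t)+(1-t)\dot u(t)\big)dt+O(h).
$$
Integrate the last term by parts. ∎

**Proposition 1 (Barrier inequalities).** *Let $u$ be a $C^2$ profile and $B=\operatorname{diag}(\beta[u](\gamma i/p))_{i\le p}$. If $u$ is increasing, then $T'T\preceq B+o_P(1)I$. If $u$ is decreasing, then $T'T\succeq B-o_P(1)I$.*

We use the inequalities of Slepian and Gordon [11] in the following form. Let $\mathcal X,\mathcal Y$ be centered continuous Gaussian processes indexed by $(x,y)$ in a product of compact sets. Suppose $\mathbb E\mathcal X_{xy}\mathcal X_{\tilde x\tilde y}\ge\mathbb E\mathcal Y_{xy}\mathcal Y_{\tilde x\tilde y}$, with equality when $x=\tilde x$. Then for every continuous deterministic $\psi$, in the stochastic order,
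$$
\max_{x,y}(\mathcal X+\psi)\le\max_{x,y}(\mathcal Y+\psi),\qquad\min_x\max_y(\mathcal X+\psi)\ge\min_x\max_y(\mathcal Y+\psi).
$$

*Proof.* Fix $m$, set $A_k=1/u((k-1)h)$, and let $b$ be the diagonal matrix equal to $b_kI$ on block $k$. The barrier of the linear interpolant of $u$ is within $O(1/m)$ of $\beta[u]$. So by Lemmas 1 and 2 it suffices to prove the assertions for $(T_m,b)$ in place of $(T,B)$, and then let $m\to\infty$.

Write $x_k$ for block $k$ of a vector $x$, and $x_{<k}$, $x_{>k}$ for the earlier and later blocks. Then $(T_mx)_k=\sqrt{a_k}x_k+G_kx_{<k}$, with independent Gaussian matrices $G_k$. When $\|T_m\|\le4$ and $\|x\|=1$,
$$
x'(T_m'T_m-b)x=\max_{\|y\|\le4}\Big\{2\sum_ky_k'G_kx_{<k}+\psi(x,y)\Big\},\qquad
\psi=2\sum_k\sqrt{a_k}\,y_k'x_k-\|y\|^2-x'bx .
$$
Take independent scalars $\chi_k$ and vectors $g_k,g_{kl}$, all with independent $\mathcal N(0,1/n)$ entries. Define
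$$
\mathcal X=2\sum_k\big(y_k'G_kx_{<k}+\chi_k\|y_k\|\|x_{<k}\|\big),\qquad
\mathcal Y=2\sum_k(\xi_k'y_k+\zeta_k'x_k),
$$
where $\xi_k=\|x_{<k}\|g_k$ and $\zeta_k=\sum_{l>k}\|y_l\|g_{lk}$. The difference of the covariances is
$$
\frac4n\sum_k\big(\|y_k\|\|\tilde y_k\|-y_k'\tilde y_k\big)\big(\|x_{<k}\|\|\tilde x_{<k}\|-x_{<k}'\tilde x_{<k}\big).
$$
This is nonnegative and vanishes when $x=\tilde x$. The $\chi_k$ terms are uniformly $o_P(1)$, so it remains to bound $\mathcal Y+\psi$.

By the law of large numbers, uniformly in $(x,y)$,
$$
\|\xi_k\|^2=h\|x_{<k}\|^2+o_P(1),\qquad\|\zeta_k\|^2=h\|y_{>k}\|^2+o_P(1),\qquad\xi_k'\zeta_k=o_P(1).
$$
Up to $o_P(1)$ we thus have
$$
\sum_kz_k\|\zeta_k\|^2=\sum_k(1-A_k)\|y_k\|^2,\qquad\sum_ke_k\|\xi_k\|^2=\sum_k\|x_k\|^2\,h\sum_{l>k}e_l .
$$
Using these relations and (3.1), expansion of the squares verifies that
$$
\mathcal Y+\psi=-\sum_kA_k\Big\|y_k-\frac{\xi_k+\sqrt{a_k}x_k}{A_k}\Big\|^2-\sum_k\frac1{z_k}\Big\|x_k-z_k\Big(\zeta_k+\frac{\sqrt{a_k}\,\xi_k}{A_k}\Big)\Big\|^2+o_P(1).
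$$

If $u$ is increasing, then $z_k>0$ and the right side is at most $o_P(1)$ for all $(x,y)$. Slepian's inequality gives the first assertion.

If $u$ is decreasing, then $z_k<0$ and $A_k\ge1$. Given $x$, choose $y_k=(\xi_k+\sqrt{a_k}x_k)/A_k$. This vector has norm at most $2+o_P(1)$, and it makes the right side at least $-o_P(1)$. Gordon's inequality gives the second assertion. ∎

## 4 The Optimal Barriers

### 4.1 The differential equation

**Lemma 3.** *The number $\kappa_*$ is finite. On $[r_1,\kappa_*]$ the function $\rho$ is increasing and satisfies $1+\rho\ge\sqrt r/3$. Furthermore,*
$$
\kappa_*=\frac{r_1}{1-\gamma}\exp\int_{r_1}^{\kappa_*}\frac{2\,dr}{r(1+\rho)} . \tag{4.1}
$$

*Proof.* The solution of (1.1) increases, and it can be continued as long as $\rho^2<r$. Put
$$
\Gamma=2r(1+\rho^2)-(r-\rho)^2=(r+\rho)^2-2(r-1)(r-\rho^2).
$$
Differentiation using (1.1) gives
$$
\frac{d\Gamma}{dr}=\frac{2(r+\rho^2)}{r(r+\rho)}\,\Gamma,\qquad
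\frac{d\log(1+\rho)}{dr}=\frac1{r(1+\rho)}+\frac{\rho(\rho-1)}{r(r+\rho)} . \tag{4.2}
$$
Since $(r_1-1)^2=4\gamma r_1$, the initial value of $\Gamma$ is $4r_1(1-\gamma)$. So $\Gamma$ stays positive. This implies $r<\rho+\sqrt{2r}(1+\rho)$, and hence $1+\rho\ge\sqrt r/3$. Integrating (4.2),
$$
\frac{r^2(1+\rho)^2}{\Gamma}=\frac{r_1}{1-\gamma}\exp\int_{r_1}^r\frac{2\,dx}{x(1+\rho(x))}.
$$
The right side is bounded in $r$. While $\rho^2<r$ we have $\Gamma\le(r+\rho)^2\le4r^2$, so the left side is at least $r/36$. Hence $\kappa_*<\infty$. At $r=\kappa_*$ the left side equals $\kappa_*$. ∎

### 4.2 Construction of the saddle point

On $[r_1,\kappa_*]$ define $Q(r)>0$ and $s(r)$ by
$$
\frac{d\log Q}{dr}=\frac1{r+\rho}\Big(\frac{(r-1)\rho}{r(1+\rho)}-\frac{d\rho}{dr}\Big),\qquad\frac{ds}{dr}=-\frac{\rho\,Q}{r(1+\rho)}, \tag{4.3}
$$
with $Q(r_1)=q:=(1-\gamma)(r_1-1)/(r_1+1)$ and $s(r_1)=\gamma$. Put $P=\rho Q$ and $s_0=s(\kappa_*)$. Regard all these quantities as functions of $s\in[s_0,\gamma]$, and set
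$$
u_+(s)=\exp\int_{s_0}^s\frac1P,\qquad u_-(s)=\exp\Big(-\int_{s_0}^s\frac1Q\Big).
$$

**Proposition 2 (Saddle point).** *We have $s_0=0$, so $u_\pm$ are smooth profiles. They have the following properties.*

*(a) $\beta[u_+]=\kappa_*\beta[u_-]$, and $\beta[u_-]$ is positive with negative derivative.*

*(b) There are a smooth probability density $f>0$ on $[0,\gamma]$ and a number $J>0$ such that $\int f\beta[u]\ge\kappa_*J$ for every increasing profile $u$, and $\int f\beta[u]\le J$ for every decreasing profile $u$. Equality holds only for $u_+$ and $u_-$, respectively.*

*Proof.* Let
$$
Z=\frac{rQ^2-P^2}{rQ+P}=Q\,\frac{r-\rho^2}{r+\rho}.
$$
We have three identities:
$$
\frac{\dot r}r=-\frac1P-\frac1Q,\qquad\dot P+r\dot Q=1-r,\qquad
\frac{\dot P+1}P+\frac Z{P^2}=\frac{\dot Q-1}Q+\frac Z{Q^2}. \tag{4.4}
$$
The first two restate (4.3). After division by $1/P+1/Q$, the third reads
$$
1-\frac r\rho\frac{d\rho}{dr}=\frac{(\rho-1)(r-\rho^2)}{\rho(r+\rho)},
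$$
which is (1.1).

Let $f>0$ be the function with integral one for which $-\dot f/(2f)$ equals the common value in the third identity. Put $F=fZ$. Then
$$
\frac d{ds}(fR^2)+2fR+2F=0\qquad\text{for both }R=P\text{ and }R=-Q. \tag{4.5}
$$

*Step 1: $\dot F=f$ and $s_0=0$.* Put $v=\kappa_*u_-$, so that $v=ru_+$ by (4.4). Let $N=u_+P+vQ$. Then
$$
\dot N=u_+(\dot P+1)+v(\dot Q-1)=2(u_+-v),\qquad\ddot N=2(u_+/P+v/Q).
$$
By the definition of $Z$ we have $FN=vfQ^2-u_+fP^2$. Differentiating with (4.5) gives $\frac d{ds}(FN)=fN+F\dot N$, so $\dot F=f$.

Multiply the two expressions for $\dot f$ by $u_+P$ and $vQ$, respectively, and add. The result is $\dot fN=-2f\dot N-F\ddot N$. Thus $FN$ has zero second derivative, and is an affine function of $s$.

At $s=\gamma$ we have $P=Q=q$ and $r=r_1$. Since $(r_1-1)^2/(r_1+1)^2=\gamma/(1+\gamma)$, at that point
$$
N=(1-\gamma)(v-u_+),\qquad Z=\frac{q^2}{1-\gamma}=\frac{\gamma(1-\gamma)}{1+\gamma}. \tag{4.6}
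$$
The logarithmic derivative of $FN$ at $\gamma$ is therefore $1/Z-2/(1-\gamma)=1/\gamma$. So $FN$ is a positive multiple of $s$. It vanishes at $s_0$, where $\rho^2=r$. Hence $s_0=0$ and $F(0)=0$.

*Step 2: part (a).* The derivatives of $\beta[u_+]$ and $\kappa_*\beta[u_-]$ are $u_+(\dot P-1)$ and $-v(\dot Q+1)$, which agree by (4.4). Their values at $\gamma$ are $u_+(1-\gamma+q)$ and $v(1-\gamma-q)$, which agree by (4.6) and are positive. Since $\dot\rho<0$, (4.4) also gives $(r+\rho)(1+\dot Q)=1+\rho-\dot\rho Q>0$. So the common derivative is negative.

*Step 3: part (b).* Let $u$ be a profile. Take $R=P$ if it increases and $R=-Q$ if it decreases. By Fubini's theorem,
$$
\int f\beta[u]=(1-\gamma)F(\gamma)u(\gamma)+\int\Big(f\frac{u^2}{\dot u}+2Fu\Big).
$$
Substitute $u^2/\dot u=2Ru-R^2\dot u+(u-R\dot u)^2/\dot u$, and integrate $fR^2\dot u$ by parts. The integrands linear in $u$ cancel by (4.5). The boundary terms at $\gamma$ cancel because $fR^2=(1-\gamma)F$ there, by (4.6). What remains is
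$$
\int f\beta[u]=f(0)R(0)^2+\int f\,\frac{(u-R\dot u)^2}{\dot u}.
$$
Put $J=f(0)Q(0)^2$. Since $P(0)^2=\kappa_*Q(0)^2$, part (b) follows. ∎

We can now define the weight function used in (1.2), and the corresponding diagonal matrix:
$$
w=\frac{2}{(1+\kappa_*)\,\beta[u_-]},\qquad D_*=\operatorname{diag}\big(w(\gamma i/p)\big)_{i\le p}.
$$
By Propositions 1 and 2(a), the spectrum of $TD_*T'$ lies within $o_P(1)$ of $[1-\varepsilon_*,1+\varepsilon_*]$. Since $\|TT'\|$ is bounded in $L^2$,
$$
\mathbb E\big(\|TD_*T'-I\|-\varepsilon_*\big)_+\to0. \tag{4.7}
$$

### 4.3 Behavior of the constant

**Proposition 3.** *The function $\kappa_*(\gamma)$ is continuous and strictly increasing, and $r_1<\kappa_*<\kappa_S$. As $\gamma\uparrow1$,*
$$
(1-\gamma)\kappa_*(\gamma)\to4(1+\sqrt2)^{2\sqrt2}\approx48.4 .
$$

*Proof.* Distinct solutions of (1.1) do not cross, which gives monotonicity. They meet the curve $\rho=\sqrt r$ transversally, with slope $r^{-1/2}$, which gives continuity.

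Apply Proposition 2(b) to the profiles $1\pm s/\sqrt\gamma$. Their barriers are constant, so they differ from $u_\pm$. We obtain $\kappa_*J<(1+\sqrt\gamma)^2$ and $J>(1-\sqrt\gamma)^2$. Hence $\kappa_*<\kappa_S$.

As $\gamma\uparrow1$, we have $\kappa_*\to\infty$ by (4.1), and $\rho$ converges locally uniformly to the solution starting from $\bar r=3+2\sqrt2$. By (4.2), this solution stays on the curve $\Gamma=0$. The relevant branch is
$$
r=\frac{x^2}2,\qquad1+\rho=\frac{x^2-2}{2(x-1)},\qquad x\ge2+\sqrt2 .
$$
Lemma 3 permits dominated convergence, so
$$
\int_{r_1}^{\kappa_*}\frac{dr}{r(1+\rho)}\to\int_{2+\sqrt2}^\infty\frac{4(x-1)\,dx}{x(x^2-2)}=\log\frac{\bar r-1}{\bar r}+\sqrt2\log(1+\sqrt2).
$$
Insert this in (4.1) and use $(\bar r-1)^2=4\bar r$. ∎

## 5 From Triangular Weights to an Eigenvalue Shrinker

The estimator $\Psi_{D_*}$ depends on a choice of coordinates. Following Sharma and Krishnamoorthy [23] and Takemura [26], we average it over a Haar orthogonal matrix $O$:
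$$
\bar\Sigma=\mathbb E_O\big[O\,\Psi_{D_*}(O'SO)\,O'\big].
$$
For fixed $O$, the matrix $O'SO$ is a sample covariance with population covariance $O'\Sigma O$. Let $T_O$ be its Bartlett factor. By convexity,
$$
L(\Sigma,\bar\Sigma)\le\mathbb E_O\|T_OD_*T_O'-I\|. \tag{5.1}
$$

To evaluate $\bar\Sigma$ we need the mean of a random projection. Let $G$ be a $p\times k$ standard Gaussian matrix, let $\Pi_k$ be the orthogonal projection onto the range of $\Lambda^{1/2}G$, and put $\pi_i(k)=\mathbb E(\Pi_k)_{ii}$. For $0<x<p$, let $t(x)$ solve $\mathrm{df}(t)=x$ and put $\phi_i(x)=\lambda_i/(\lambda_i+t(x))$. Extend $\phi_i$ by $0$ for $x\le0$ and by $1$ for $x\ge p$.

The approximation $\pi_i(k)\approx\phi_i(k)$ is due to Dereziński, Liang, Liao and Mahoney [7], under a stable rank condition. We need a version valid for every spectrum.

**Lemma 4.** *Fix $\delta\in(0,1)$. As $p\to\infty$, uniformly in $\Lambda\succ0$, $i$ and $0\le k\le p$,*
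$$
\phi_i(k-\delta p)-o(1)\le\pi_i(k)\le\phi_i(k+\delta p)+o(1).
$$

*Proof.* Let $g_j'$ be the rows of $G$. Put $M=\sum_j\lambda_jg_jg_j'$ and $M_j=M-\lambda_jg_jg_j'$, so that $(\Pi_k)_{ii}=\lambda_ig_i'M^{-1}g_i$. For $\mu\ge0$ set $q_j=g_j'(M_j+\mu)^{-1}g_j$ and $\tau=\operatorname{tr}(M+\mu)^{-1}$. With $\psi(x)=x/(1+x)$, the Sherman–Morrison formula gives
$$
\lambda_jg_j'(M+\mu)^{-1}g_j=\psi(\lambda_jq_j),\qquad k=\sum_j\psi(\lambda_jq_j)+\mu\tau. \tag{5.2}
$$

Suppose that with probability $1-o(1)$ all the matrices $M_j+\mu$ are at least $cpI$, where $c=c(\delta)>0$. Given such an $M_j$, the variable $q_j$ has mean $\operatorname{tr}(M_j+\mu)^{-1}$ and fourth central moment $O(p^{-2})$. By interlacing, this mean is within $1/(cp)$ of $\tau$. A union bound gives
$$
\max_j|q_j-\tau|\to_P0, \tag{5.3}
$$
uniformly in $\Lambda$ and $k$. We will also use that $\psi(\theta x)$ lies between $\psi(x)$ and $\theta\psi(x)$, and that $\pi_i$ and $\phi_i$ are unchanged by rescaling $\Lambda$.

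*Lower bound.* We may assume $k>\delta p$. Rescale so that $\sum\psi(\lambda_j)=k-\delta p$, and take $\mu=\delta p/2$. Then (5.3) holds. If $q_i<1$, then (5.2) and (5.3) force $k\le(1+o_P(1))(k-\delta p/2)$, which has probability $o(1)$. If $q_i\ge1$, then $(\Pi_k)_{ii}\ge\psi(\lambda_iq_i)\ge\psi(\lambda_i)=\phi_i(k-\delta p)$.

*Upper bound.* We may assume $1\le k<p-\delta p$. Rescale so that $\sum\psi(\lambda_j)=k+\delta p$, and take $\mu=0$. At least $k+\delta p/2$ of the $\lambda_j$ are at least $\delta/2$. The Gaussian singular value bound therefore gives $M_j\succeq cpI$ for all $j$, outside an event of exponentially small probability. So (5.3) holds again. If $q_i>1$, then $k\ge(1-o_P(1))(k+\delta p)$, which has probability $o(1)$. If $q_i\le1$, then $(\Pi_k)_{ii}\le\psi(\lambda_i)=\phi_i(k+\delta p)$. ∎

**Lemma 5 (The average is a scalar shrinker).** *Uniformly over $S\succ0$,*
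$$
(1-o(1))\bar\Sigma\preceq\hat\Sigma_*\preceq(1+o(1))\bar\Sigma .
$$

*Proof.* Both rules are orthogonally equivariant, so take $S=\Lambda$. Write the QR decomposition of $\Lambda^{1/2}O$ as $\tilde OR'$. Then $R=\operatorname{chol}(O'\Lambda O)$ and $OR=\Lambda^{1/2}\tilde O$. Hence
$$
O\Psi_{D_*}(O'\Lambda O)O'=\Lambda^{1/2}\tilde OD_*\tilde O'\Lambda^{1/2}.
$$
The projection onto the first $k$ columns of $\tilde O$ has the law of $\Pi_k$, and its mean is diagonal by sign symmetry. So $\bar\Sigma$ is diagonal. Put $d(x)=w(\gamma x/p)$. Summation by parts gives
$$
\frac{\bar\Sigma_{ii}}{\lambda_i}=\sum_{k=1}^pd(k)\big(\pi_i(k)-\pi_i(k-1)\big)=d(p)-\int_0^p\pi_i(\lfloor x\rfloor)\,\frac{\gamma}{p}\dot w(\gamma x/p)\,dx .
$$
The substitution $x=\mathrm{df}(t)$ in (1.2), followed by integration by parts, gives the same expression for $\eta_*(\lambda_i)/\lambda_i$ with $\phi_i(x)$ in place of $\pi_i(\lfloor x\rfloor)$. Since $\phi_i$ increases from $0$ to $1$, Lemma 4 yields
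$$
\int_0^p|\pi_i(\lfloor x\rfloor)-\phi_i(x)|\,dx\le\int_{\mathbb R}\big(\phi_i(x+\delta p)-\phi_i(x-\delta p-1)\big)dx+o(p)=2\delta p+o(p).
$$
As $\delta$ is arbitrary, the two ratios differ by $o(1)$, uniformly. Both are at least $w(0)>0$. ∎

Combining (4.7), (5.1) and Lemma 5 gives
$$
\sup_\Sigma\mathbb E\big(L(\Sigma,\hat\Sigma_*)-\varepsilon_*\big)_+\to0 .
$$
Since
$$
L\le\varepsilon<1\quad\text{implies}\quad K\le\frac{1+\varepsilon}{1-\varepsilon}, \tag{5.4}
$$
both upper bounds of Theorem 1 are proved.

## 6 Optimality Among All Procedures

We now show that no estimator does better, even if it is allowed a very large number of attempts.

**Theorem 2 (Strong converse).** *Assume [Asy($\gamma$)] and let $1\le\kappa<\kappa_*$. There are constants $c>0$ and $M_0<\infty$, depending only on $(\kappa,\gamma)$, and priors supported on matrices of condition number at most $M_0$, with the following property. If $\Sigma$ is drawn from the prior, then uniformly over all lists $(\hat\Sigma_j)$ of at most $e^{cn^2}$ estimators,*
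$$
\mathbb P\Big\{\min_jK(\Sigma,\hat\Sigma_j)\le\kappa\Big\}\to0 .
$$

With a list of length one and (5.4), this gives the lower bounds of Theorem 1.

### 6.1 A nearly invariant prior

The next lemma is a quantitative form of the Hunt–Stein argument [14, 15]. It holds for every $n\ge p\ge2$.

**Lemma 6 (Reduction to the Bartlett factor).** *Let $\Omega$ be positive diagonal, and let $\mathcal E$ be an event determined by $T$ on which $\|U-I\|_\Omega\le\delta$. Let $\Sigma=\Theta\Theta'$, with $\Theta$ uniform among the unit lower triangular matrices satisfying $\|\Theta-I\|_\Omega\le1/2$. Then every estimator satisfies*
$$
\mathbb P\{K(\Sigma,\hat\Sigma)\le\kappa,\ \mathcal E\}\le(1+3\delta)^{p(p-1)/2}\sup_{B(\cdot)}\mathbb P\{K(B(\Delta),T'T)\le\kappa,\ \mathcal E\},
$$
*where $B(\cdot)$ ranges over measurable positive definite functions of $\Delta$. Also $\operatorname{cond}(\Sigma)\le9\operatorname{cond}(\Omega)^4$.*

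*Proof.* By sufficiency, and by conditioning on any auxiliary randomness, we may take $\hat\Sigma$ to be a positive definite function of $S$. Put $Y=\Theta U$. Then $\operatorname{chol}(S)=Y\Delta$, so $\hat\Sigma$ is a function of $(Y,\Delta)$. Define $B(Y,\Delta)=(Y\Delta)'\hat\Sigma^{-1}(Y\Delta)$. Since $\Theta^{-1}=T(Y\Delta)^{-1}$, we have $\Theta^{-1}\hat\Sigma\,\Theta'^{-1}=TB^{-1}T'$. Hence
$$
K(\Sigma,\hat\Sigma)=K(B(Y,\Delta),T'T).
$$
Let $\mathcal B(x)$ be the set of unit lower triangular matrices within distance $x$ of $I$ in the norm $\|\cdot\|_\Omega$. For fixed $T$, the map $\Theta\mapsto\Theta U$ has Jacobian one. On $\mathcal E$ it sends $\mathcal B(\frac12)$ into $\mathcal B(\frac{1+3\delta}2)$. By Fubini's theorem, the probability in question is at most
$$
\frac1{\operatorname{vol}\mathcal B(\frac12)}\int_{\mathcal B(\frac{1+3\delta}2)}\mathbb P\{K(B(y,\Delta),T'T)\le\kappa,\ \mathcal E\}\,dy .
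$$
The two sets are balls in a normed space of dimension $p(p-1)/2$, which gives the stated factor. The last claim follows from $\|\Theta\|_\Omega\le3/2$ and $\|\Theta^{-1}\|_\Omega\le2$. ∎

### 6.2 Barriers are necessary

Let $(c_{kl})_{k>l}$ be a free family of standard circular elements in a $C^*$-algebra with faithful trace $\varphi$. Let $\mathsf t$ be the lower triangular $m\times m$ matrix with diagonal entries $\sqrt{a_k}$ and entries $\sqrt h\,c_{kl}$ below the diagonal. We use two standard facts.

First, by Voiculescu's asymptotic freeness theorem [1, Section 5.4], $T_m$ converges in expected $*$-distribution to $\mathsf t$, jointly with the projections onto the blocks. (Making the blocks equal in size is a perturbation of bounded rank.) In particular $\|\mathsf t\|\le4$.

Second, write $E=\mathrm{id}\otimes\varphi$. Let $\mathsf s$ be a centered self-adjoint matrix-valued semicircular element, and let $H_0$ be a self-adjoint matrix with scalar entries such that $H_0-\mathsf s$ is invertible. Then $\mathcal G=E[(H_0-\mathsf s)^{-1}]$ solves the Dyson equation
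$$
\big(H_0-E[\mathsf s\,\mathcal G\,\mathsf s]\big)\mathcal G=I. \tag{6.1}
$$
This holds with $H_0+i\delta I$ in place of $H_0$ for every $\delta>0$ [12, 21], and invertibility allows $\delta\downarrow0$.

We identify $b\in\mathbb R^m$ with the corresponding diagonal, or block-scalar, matrix.

**Lemma 7.** *Let $1\le\kappa<\kappa_*$. There is $\epsilon>0$ such that, for all sufficiently large $m$, no $b\in[0,16]^m$ satisfies*
$$
b-\epsilon\preceq\mathsf t^*\mathsf t\preceq\kappa b+\epsilon .
$$

*Proof.* Choose $\epsilon$ with $2\epsilon(1+\kappa)<(\kappa_*-\kappa)J$. Below, constants $C$ depend on $(\epsilon,\kappa,\gamma)$ but not on $m$. Suppose that $b$ satisfies the inequalities. Put $b^+=\kappa b+2\epsilon$ and $b^-=b-2\epsilon$. For either sign,
$$
\epsilon\preceq\pm(b^\pm-\mathsf t^*\mathsf t)\preceq C .
$$
By the Schur complement formula,
$$
\mathsf H=\begin{pmatrix}I&-\mathsf t\\-\mathsf t^*&b^\pm\end{pmatrix}
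$$
is invertible, with $\|\mathsf H^{-1}\|\le C$. The lower right corner of its inverse is $(b^\pm-\mathsf t^*\mathsf t)^{-1}$. Let $(e_1,\dots,e_m,z_1,\dots,z_m)$ be the diagonal of $\mathcal G=E[\mathsf H^{-1}]$. Then $1/C\le\pm z_k\le1/\epsilon$.

Apply (6.1) with $H_0=E[\mathsf H]$. The matrix $E[\mathsf s\mathcal G\mathsf s]$ is diagonal, with entries $h\sum_{l<k}z_l$ in its first half and $h\sum_{l>k}e_l$ in its second. Put $A_k=1-h\sum_{l<k}z_l$ for $k\le m+1$. After reordering the coordinates, (6.1) says that
$$
\mathcal G^{-1}=\bigoplus_{k=1}^m\begin{pmatrix}A_k&-\sqrt{a_k}\\-\sqrt{a_k}&b_k^\pm-h\sum_{l>k}e_l\end{pmatrix}. \tag{6.2}
$$

For the minus sign, $1\le A_k\le1+1/\epsilon$. For the plus sign, $0\prec\mathcal G\preceq C$, so (6.2) gives $1/C\le A_k\le1$ for $k\le m$. In that case also $A_{m+1}=A_m-hz_m\ge1/(2C)$ when $m$ is large.

Inverting the $2\times2$ blocks in (6.2) now gives exactly the relations (3.1), with $b^\pm$ in place of $b$. By Lemma 2, $b^+$ is within $C/m$ of the barrier of an increasing profile, and $b^-$ is within $C/m$ of the barrier of a decreasing profile. Put $\bar b=\int f(s)\,b_{\lceil s/h\rceil}\,ds$. Proposition 2(b) gives
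$$
\kappa\bar b+2\epsilon\ge\kappa_*J-C/m,\qquad\bar b-2\epsilon\le J+C/m .
$$
Thus $(\kappa_*-\kappa)J\le(1+\kappa)(2\epsilon+C/m)$, which fails for large $m$. ∎

### 6.3 A bound at speed $n^2$

**Proposition 4.** *Let $1\le\kappa<\kappa_*$. There are $m$ and $c_1>0$ such that, for all large $n$,*
$$
\sup_{B(\cdot)}\mathbb P\{K(B(\Delta),T'T)\le\kappa,\ \mathcal E_m\}\le e^{-c_1n^2}.
$$

*Proof.* Take $\epsilon$ and $m$ as in Lemma 7, with $32/\sqrt m\le\epsilon/2$. For a deterministic $p\times p$ matrix $0\preceq B\preceq16I$, define
$$
H(B,T_m)=\frac1p\operatorname{tr}\Big[(T_m'T_m-\kappa B-\epsilon)_++(B-\epsilon-T_m'T_m)_+\Big].
$$
This function is convex in $B$. The law of $T_m$ is invariant under conjugation by block-diagonal orthogonal matrices. Averaging $B$ over such conjugations gives a block-scalar matrix $b\in[0,16]^m$, and Jensen's inequality gives $\mathbb EH(B,T_m)\ge\mathbb EH(b,T_m)$.

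The latter expectation is Lipschitz in $b$, uniformly in $n$. It therefore converges, uniformly in $b$, to the corresponding normalized trace for $\mathsf t$. By Lemma 7 and faithfulness of the trace, this limit is positive at every $b$. By compactness, there is $c_0>0$ such that $\mathbb EH(B,T_m)\ge2c_0$ for all $B$ and all large $n$.

On $\{\|T_m\|\le4\}$, the function $H(B,\cdot)$ is bounded by a constant and is $(16/\sqrt p)$-Lipschitz in Frobenius norm. Extend it from this set to a function $\tilde H$ with the same two bounds. Then $\mathbb E|H-\tilde H|\to0$ uniformly in $B$, so $\mathbb E\tilde H\ge c_0$ for large $n$. The random entries of $T_m$ are Gaussian with variance $1/n$. Gaussian concentration gives
$$
\mathbb P\{H(B,T_m)=0,\ \|T_m\|\le4\}\le\exp(-c_0^2np/512). \tag{6.3}
$$

Finally, normalize $B(\Delta)$ to have norm one. On the event in the proposition, there is $t\in(0,16]$ with $tB(\Delta)\preceq T'T\preceq\kappa tB(\Delta)$. On that event we also have $\|T'T-T_m'T_m\|\le\epsilon/2$. Hence $H(\tilde tB(\Delta),T_m)=0$ for some $\tilde t$ in a fixed grid of mesh $\epsilon/(2\kappa)$ in $[0,16]$. Condition on $\Delta$, which is independent of $T_m$, and sum (6.3) over the grid. ∎

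*Proof of Theorem 2.* Take $m$ and $c_1$ from Proposition 4, and put $c=c_1/3$. Choose $m'$ so large that $\delta=12/\sqrt{m'(1-\gamma)}$ satisfies $3\delta/2\le c$. Use the prior of Lemma 6, with $\Omega=\Omega_{m'}$ and $\mathcal E=\mathcal E_m\cap\mathcal E_{m'}$. Its matrices have condition number at most $M_0=9\cdot16^{m'}$. A union bound over the list gives
$$
\mathbb P\Big\{\min_jK(\Sigma,\hat\Sigma_j)\le\kappa\Big\}\le\mathbb P(\mathcal E^c)+e^{cn^2}\,e^{cn^2}\,e^{-3cn^2}\to0. \qquad ∎
$$

The oracle of [8, Section 8] keeps the sample eigenvectors and chooses its eigenvalues with full knowledge of $\Sigma$. In the worst case this knowledge does not help.

**Corollary 1 (Oracle bound).** *For each $\kappa<\kappa_*$ there is a sequence of matrices $\Sigma$ of bounded condition number such that*
$$
\mathbb P\{K(\Sigma,VDV')\le\kappa\text{ for some positive diagonal }D\}\to0 .
$$

*Proof.* We may assume $\kappa\ge1$. Apply Theorem 2 at a level $\kappa'\in(\kappa,\kappa_*)$. A successful $D$ has condition number at most $\kappa M_0$. Rescale its entries into $[1,\kappa M_0]$ and round them up to integer powers of $\kappa'/\kappa$. The loss is then at most $\kappa'$, and the rounded matrix belongs to a fixed list of $e^{O(p)}$ matrices. So the probability tends to zero under the prior, and hence along some sequence in its support. ∎

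## 7 Nearly Square Data

When $p$ is close to $n$, the improvement over $S$ is a change of rate. At $n=p$, the loss $K(\Sigma,S)$ has order $p^2$ [10].

**Theorem 3 (Minimax rate for all sample sizes).** *Let $n\ge p\ge2$ and $\nu=n-p+1$.*

*(a) Let $D=\operatorname{diag}\big((n/(n-i+1))^{3/2}\big)_{i\le p}$. For each $\alpha>0$ there is $C_\alpha$, depending only on $\alpha$, such that $\mathbb P\{K(\Sigma,\Psi_D(S))>C_\alpha n/\nu\}\le\alpha$ for every $\Sigma$.*

*(b) Every estimator satisfies $\sup_\Sigma\mathbb P\{K(\Sigma,\hat\Sigma)>n/(4\nu)\}\ge1/4$.*

*Proof.* (a) Constants $C$ are absolute. For $j\ge0$ put $\theta_j=2^j\nu/n$, and let $I_j$ be the set of $i\le p$ with $\theta_j\le(n-i+1)/n<2\theta_j$.

The columns of $T$ indexed by $I_j$ lie in a lower right corner of $T$. This corner is $n^{-1/2}$ times the Cholesky factor of a standard Wishart matrix whose dimension and degrees of freedom are at most $2n\theta_j$. Its expected squared norm is thus at most $C\theta_j$. Hence
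$$
\mathbb E\|TDT'\|\le C\sum_j\theta_j^{-1/2}\le C(n/\nu)^{1/2}.
$$

For an $n\times i$ standard Gaussian matrix $G$, with $2\le i\le n$, and for $x\ge1$,
$$
\mathbb P\Big\{s_{\min}(G)\le\frac{n-i+1}{e\,x\sqrt n}\Big\}\le\frac1x;
$$
see [4] and [13, Proposition A.3]. Let $R_j$ consist of the rows of $T^{-1}$ indexed by $I_j$. Its norm is at most that of the inverse of the leading $i\times i$ corner of $T$, where $i=\max(I_j\cup\{2\})$. The latter norm has the law of $\sqrt n/s_{\min}(G)$. So $\mathbb E\|R_j\|^{1/2}\le C\theta_j^{-1/2}$. By subadditivity of the fourth root,
$$
\mathbb E\|(TDT')^{-1}\|^{1/4}\le\sum_j(2\theta_j)^{3/8}\,\mathbb E\|R_j\|^{1/2}\le C(n/\nu)^{1/8}.
$$
Markov's inequality, applied to the two moment bounds, proves (a).

(b) Let $M=T'T$ and $\mathsf J=\operatorname{diag}(1,\dots,1,-1)$. Given $\Delta$, the matrices $M$ and $\mathsf JM\mathsf J$ have the same law. Put $\Xi=M_{pp}(M^{-1})_{pp}\ge1$, and let $x$ be the last column of $M^{-1}$. Then
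$$
\frac{x'\mathsf JM\mathsf Jx}{x'Mx}=4\Xi-3\ge\Xi .
$$
Testing with $x$ and $\mathsf Jx$ gives, for every $B\succ0$,
$$
\Xi^2\le K(M,\mathsf JM\mathsf J)\le K(B,M)\,K(B,\mathsf JM\mathsf J).
$$
Hence $2\,\mathbb P\{K(B(\Delta),M)\le\kappa\}\le1+\mathbb P\{\Xi\le\kappa\}$.

Let $T_0$ be the leading $(p-1)\times(p-1)$ corner of $T$, and let $(g',T_{pp})$ be its last row. Then $\Xi=1+g'(T_0'T_0)^{-1}g$. Since $g$ is isotropic and independent of $T_0$, Hotelling's distribution shows that $\Xi-1$ is a ratio $\chi^2_{p-1}/\chi^2_{\nu+1}$ of independent variables. So $\mathbb E\,\Xi^{-1}=(\nu+1)/(n+1)\le2\nu/n$.

For $\kappa=n/(4\nu)$, Markov's inequality now gives $\mathbb P\{K(B(\Delta),M)\le\kappa\}\le3/4$. Apply Lemma 6 with $\Omega=\operatorname{diag}(\omega^{-i})$ and $\mathcal E=\{\|U-I\|_\Omega\le\delta\}$. As $\omega\to\infty$ we have $\mathbb P(\mathcal E)\to1$. Letting $\delta\to0$ afterwards proves (b). ∎

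## 8 Beyond Gaussian Data

**Theorem 4 (Universality).** *Assume [Asy($\gamma$)]. Let $X_i=AZ_i$, where $A$ is an invertible $p\times p$ matrix and $\Sigma=AA'$. Suppose the coordinates of all the $Z_i$ are i.i.d. from a fixed law with mean zero, variance one, and a finite moment of some order greater than four. Then for every $\delta>0$,*
$$
\sup_A\mathbb P\{L(\Sigma,\hat\Sigma_*)>\varepsilon_*+\delta\}\to0 .
$$

We use the spectrum universality theorem of Brailovskaya and van Handel [3]. Let $\mathcal L$ be a $d\times d$ self-adjoint matrix, equal to a deterministic matrix plus a sum of independent centered self-adjoint matrices of norm at most $R$. Put
$$
\sigma^2=\|\mathbb E(\mathcal L-\mathbb E\mathcal L)^2\|,\qquad\sigma_*^2=\sup_{\|x\|=\|y\|=1}\mathbb E|\langle x,(\mathcal L-\mathbb E\mathcal L)y\rangle|^2 .
$$
Then with probability at least $1-de^{-t}$, the spectrum of $\mathcal L$ is within Hausdorff distance $C(\sigma_*t^{1/2}+R^{1/3}\sigma^{2/3}t^{2/3}+Rt)$ of the spectrum of a Gaussian matrix with the same mean and covariance.

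*Proof.* Let $Z$ be the $n\times p$ matrix with rows $Z_i'$. By [2], with probability tending to one the spectrum of $Z'Z/n$ lies in $[(1-\sqrt\gamma)^2/2,\,5]$. We work on this event.

For fixed $O$, write $O'A=\operatorname{chol}(O'\Sigma O)\,O_1$ with $O_1$ orthogonal. Then (5.1) holds with $T_O=\operatorname{chol}(Y'Y)$, where $Y=ZO_1'/\sqrt n$, and its integrand is bounded. Lemma 5 is deterministic. So it suffices to show, for every deterministic sequence $O_1$, that $T=\operatorname{chol}(Y'Y)$ satisfies $\|TD_*T'-I\|\le\varepsilon_*+o_P(1)$.

Replace $D_*$ by the matrix $D_m$ equal to $w(kh)I$ on block $k$. This costs $O(1/m)$. Put $\omega_1=w(h)$ and $\omega_k=w(kh)-w((k-1)h)>0$ for $k\ge2$. Let $E_k$ be the span of the coordinates in the blocks before $k$. Since $T'$ maps $E_k$ onto itself,
$$
x'TD_mT'x=\sum_k\omega_k\min_{y^k\in E_k}\|Y(x-y^k)\|^2 . \tag{8.1}
$$
Define a linear map $\mathcal Z$ on $\mathbb R^p\oplus E_1\oplus\dots\oplus E_m$ by $\mathcal Z(x,y^1,\dots,y^m)=(\sqrt{\omega_k}\,Y(x-y^k))_{k\le m}$. Let $\Pi$ be the projection onto the $x$ component, and set
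$$
\mathcal L(z)=\begin{pmatrix}-z\Pi&\mathcal Z'\\\mathcal Z&-I\end{pmatrix}.
$$
Eliminate first the block $-I$ and then the $y$ variables. The eliminated blocks have bounded inverses, and by (8.1) the resulting Schur complement is $TD_mT'-z$. So for bounded $z$,
$$
\|(TD_mT'-z)^{-1}\|\le\|\mathcal L(z)^{-1}\|\le C_m\big(1+\|(TD_mT'-z)^{-1}\|\big). \tag{8.2}
$$

Let $\mathcal C=\{z\in[0,5w(\gamma)]:|z-1|\ge\varepsilon_*+C/m\}$, with $C$ large and independent of $m$. For Gaussian $Z$, (4.7) and (8.2) show that with probability tending to one, the spectrum of $\mathcal L(z)$ avoids a fixed interval $(-c_m,c_m)$ for all $z\in\mathcal C$.

For general $Z$, truncate the entries at $n^{1/2-\alpha}$ for a small $\alpha>0$, then recenter and rescale them. By the moment assumption this changes $Y$, and hence $\mathcal L(z)$, by $o_P(1)$ in norm. The centered part of $\mathcal L(z)$ is a sum of $m$ terms $B_1ZB_2/\sqrt n$ and their transposes, with $B_1,B_2$ deterministic and bounded. Thus $\sigma=O(1)$, $\sigma_*=O(n^{-1/2})$ and $R=O(n^{-\alpha})$.

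Apply the universality theorem with $t=2\log n$. For each $z\in\mathcal C$, the spectrum of $\mathcal L(z)$ avoids $(-c_m/2,c_m/2)$ with probability tending to one. By (8.2), applied on a finite $c_m/4$-net of $\mathcal C$, the spectrum of $TD_mT'$ then misses $\mathcal C$. Let $m\to\infty$. ∎

## 9 Discussion

By Proposition 3, $\varepsilon_*$ is an increasing bijection of $(0,1)$ onto itself. Theorem 1 therefore identifies the sample size needed for relative spectral error $\varepsilon$ as $(1+o(1))\,p/\varepsilon_*^{-1}(\varepsilon)$. Donoho and Ghorbani [9] show that the worst ratio of ideal to realized Sharpe ratio, or Fisher separation, is $(K^{1/2}+K^{-1/2})/2$. So the theorem also gives the best guarantees of that kind that hold for every covariance. The starting point $r_1$ of (1.1) coincides with the worst-case value of their optimal loss over spiked models.

Several ingredients of the proof are classical. The minimax role of triangular estimators goes back to [14, 15], and rotation averaging to [23, 26]. Takemura and Sheena [27] related triangular weights to widely dispersed spectra in fixed dimension. For quadratic and entropy losses the best weights follow from moments of $T$. For operator norms they depend on both spectral edges of $TDT'$ at once.

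Our barriers are in the spirit of Lehner's variational formula [19] and its singular value version by Parmaksiz and van Handel [22]. Gaussian comparison has been used to prove bounds of Lehner's type by Collins and Yamagishi [5] and by Stojnic [25]. The new elements here are the solution of the two-edge problem, the shrinker (1.2), the strong converse, and the rate for nearly square data.

Theorem 1 concerns the worst case. For a particular population spectrum, such as a spiked one, a shrinker designed for that spectrum can do better than $\eta_*$. We have not identified the optimal operator norm shrinker for each limiting spectrum, nor the minimax constant for the unnormalized loss $\|\hat\Sigma-\Sigma\|$, which lacks the invariance used here.
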